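# Statistical Randomized Encodings of Degree Two for All Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A randomized encoding represents a function $f(\mathbf x)$ by a vector of polynomials in $\mathbf x$ and in uniformly random field elements. The value of this vector should reveal $f(\mathbf x)$ and hide everything else about $\mathbf x$. Ishai and Kushilevitz showed in 2000 that degree three suffices for every function, and that degree two does not if privacy must be perfect. Whether degree two suffices with statistical privacy was left open.

This work shows that it does, over every finite field. The encoding answers a hidden random query, as in private information retrieval, and covers the answer by an additive mask that can be cancelled only if the query is well formed. For formulas and branching programs, error $2^{-\kappa}$ costs a factor of order $\kappa^2$ over a polynomial size. Over $\mathbb F_2$, decoding is always correct and each output bit depends on three bits. It follows that any one-way function in $\mathrm{NC}^1$ yields one of degree two and locality three, and that approximating the entropy of a quadratic map is as hard as for a cubic map.

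## I. Introduction

Many cryptographic tasks become easier when the function to be computed has low degree. Randomized encodings, introduced by Ishai and Kushilevitz [1], exploit this by replacing a function with a low-degree randomized map that carries the same information. Every function has an encoding of degree three with perfect privacy and correctness, and its size is polynomial in the size of a branching program for the function [1], [2], [3]. Applebaum, Ishai and Kushilevitz [4] used this to obtain one-way functions in which every output bit depends on four input bits, from any one-way function in $\mathrm{NC}^1$.

Degree two has resisted these methods. The Boolean functions that have a perfectly private quadratic encoding were characterized in [1], and they form a very small class. That argument does not exclude a negligible privacy error, and the statistical case has remained a central question of the area [4], [5], [6]. Two related gaps have the same origin. Locality three was reached in [4] only under a specific assumption on decoding random linear codes. Likewise, Dvir, Gutfreund, Rothblum and Vadhan [7] proved that approximating the entropy of a polynomial map is complete for the zero-knowledge class $\mathrm{SZK}_L$ in degree three, but not in degree two.

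Progress has come from relaxing the model. Multiparty randomized encodings [6] let each party preprocess its own data by an arbitrary function. They reach degree two against a dishonest minority [6], against two thirds of the parties [8], or against any coalition if multiplicative correlations are supplied from outside [9]. Additive randomized encodings [10] also allow arbitrary local preprocessing, after which the results are added. Bitansky, Erabelli, Garg and Ishai [11] showed that every function has such an encoding with statistical privacy, although perfect privacy is impossible in general [10]. These are the closest earlier results. None of them bounds the degree of the preprocessing, so none gives a quadratic encoding in the sense of [1].

Our encoding resembles the private information retrieval (PIR) scheme of Shmuel and Cohen [12] for the Gaussian multiple-access channel, which builds on [13]. There, each answer is bilinear in a random query and the database. The servers are merged into two groups, and the receiver decodes a linear combination of the two group signals. The queries are matched to the coefficients of this combination, so that their random part cancels.

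### A. Main Contributions

We prove that every function has a quadratic encoding with statistical privacy. To our knowledge, this was not previously known over any field.

Our encoding shares two features with [12]: the answers are bilinear in a hidden query and the data, and a mask cancels after two signals pass through a linear channel. In PIR, however, a user prepares a well-formed query. A quadratic encoding has only uniform randomness, and preparing the query would raise the degree to three. We therefore draw the query at random and *use its own randomness as the channel coefficients*. If the query is well formed, the channel is invertible, the mask cancels, and the coefficients stay hidden. Otherwise the channel is singular, and the mask hides the answers.

The results are as follows.

- Over every finite field, every function has a quadratic encoding with arbitrarily small errors. The construction is efficient for formulas and branching programs.
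- Over $\mathbb F_2$, the encoding is perfectly correct and has locality three. In general, the degree cannot be lowered and the privacy error cannot be removed.
- One-way functions of degree two and locality three follow from any one-way function in $\mathrm{NC}^1$.
- The hardness of entropy approximation in [7] extends to quadratic maps.

### B. Paper Outline

Section II defines the problem and collects known reductions. Section III encodes a single cubic gate and gives a converse. Section IV treats arbitrary functions and derives the consequences.

## II. System Model and Problem Statement

### A. Notational Conventions

We write $\mathbb F$ for a finite field with $q$ elements and $\mathbb F^*$ for its nonzero elements. Vectors are in boldface, logarithms are binary, and $\mathrm{SD}$ denotes statistical (total variation) distance. The security parameter $\kappa$ is a positive integer. Unless stated otherwise, all random elements are uniform and independent.

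### B. System Model

Let $f:\mathbb F^n\to\mathbb F^l$. An *encoding* of $f$ is a polynomial map $\hat f(\mathbf x,\mathbf r)$ with values in $\mathbb F^M$. The vector $\mathbf r$ is uniformly random and is not given to the decoder. Neither $\mathbf x$ nor $\mathbf r$ is preprocessed. There are two requirements.

*Correctness with error $\delta$.* There is a decoder that, for every $(\mathbf x,\mathbf r)$, maps $\hat f(\mathbf x,\mathbf r)$ either to $f(\mathbf x)$ or to an erasure symbol. For every $\mathbf x$, the erasure probability is at most $\delta$. The case $\delta=0$ is called perfect correctness.

*Privacy with error $\epsilon$.* There is a randomized simulator $\mathsf{Sim}$ such that, for every $\mathbf x$,

$$
\mathrm{SD}\big(\hat f(\mathbf x,\mathbf r),\ \mathsf{Sim}(f(\mathbf x))\big)\le\epsilon .
$$

### C. Performance Metric

The *degree* of an encoding is the largest total degree of a coordinate in $(\mathbf x,\mathbf r)$ jointly. Its *locality* is the largest number of variables on which a coordinate depends. Its *length* is $M$, and its *size* is the total number of monomials, where a zero coordinate counts as one monomial.

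**Remark 1 (Degree one).** The output of an affine encoding is uniform on a coset of a fixed subspace, so two inputs give equal or disjoint distributions. If $\epsilon<1/2$ and $\delta<1$, the nonempty fibers of $f$ must therefore be cosets of one subspace. Thus degree two is the least possible in general.

### D. Known Reductions

A *branching program* is a directed acyclic graph with a source and a sink, whose edges are labelled by affine functions of single input variables. It computes the sum, over all source-to-sink paths, of the product of the labels. Every function $\mathbb F^n\to\mathbb F$ is a polynomial and hence has such a program. A Boolean formula has one over $\mathbb F_2$ of linear size.

**Theorem 1 ([2], [3]; see also [4]).** *If the coordinates of $f$ are computed by branching programs with $S$ vertices in total, then $f$ has an encoding of degree three with $\epsilon=\delta=0$ and size polynomial in $S$. The encoding, its decoder and its simulator are computable in polynomial time.*

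We also use three elementary operations from [4]. Let $p=\mu_1+\dots+\mu_L$ be a sum of monomials, and fix the values of its variables.

*1) Splitting.* With $\rho_0=\rho_L=0$ and the other $\rho_t$ random, the vector

$$
(\mu_t+\rho_t-\rho_{t-1})_{t=1}^L \tag{1}
$$

is uniform among the vectors whose entries sum to $p$.

*2) Localizing.* Over $\mathbb F_2$, with $\tau_0=\tau_L=0$ and the other $\tau_t$ and all $\rho_t$ random, the vector

$$
\big((\mu_t+\rho_t)_{t=1}^L,\ (\tau_{t-1}+\rho_t+\tau_t)_{t=1}^L\big) \tag{2}
$$

is uniform among the vectors whose entries sum to $p$. Indeed, its entries have this sum, and it determines its $2L-1$ random bits. If $p$ is quadratic, then (2) is quadratic and has locality three.

*3) Composing.* Suppose $p(\mathbf x,\mathbf r')$ encodes $f$ with no error, and $\hat p$ encodes $p$, as a function of $(\mathbf x,\mathbf r')$, with errors $\epsilon,\delta$. Then $\hat p$ encodes $f$ with the same errors, by composing the decoders and the simulators.

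## III. Encoding a Single Cubic Gate

Each entry of (1) involves one monomial. Together with Theorem 1, this reduces the problem to the function

$$
g(\mathbf x)=x_1x_2x_3+x_4 .
$$

We first encode $g$ assuming that a well-formed query is available, and then remove this assumption.

### A. A Scheme with a Trusted Query

For $a,b,c\in\mathbb F$, put $e=ab-c$. Define the *query* by

$$
Q_{ij}=ij+ib+ja+c=(i+a)(j+b)-e,\qquad (i,j)\in\mathbb F^2. \tag{3}
$$

The query is affine in $(a,b,c)$. We call it *well formed* if $e=0$. Over $\mathbb F_2$, a well-formed query is a unit vector pointing at a hidden position, like the sum of the two queries in [12].

Put $\alpha=x_1-a$ and $\beta=x_2-b$. With random $s_{ij},s'_{ij}\in\mathbb F$, define the *answers* by

$$
A_{ij}=Q_{ij}x_3+x_4+s_{ij}(\alpha-i)+s'_{ij}(\beta-j). \tag{4}
$$

Let

$$
\mathbf d=\big(\alpha,\beta,(A_{ij})\big)\in\mathbb F^k,\qquad k=q^2+2 .
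$$

Every entry of $\mathbf d$ has degree at most two when $c$ is counted as a variable. This step is standard: it combines a multiplication triple [14] with conditional disclosure under a linear condition [15], [1]. Related correlations are assumed in [9].

**Lemma 1.** *Let $a,b$ be uniform and $c=ab$. Then $A_{\alpha\beta}=g(\mathbf x)$, and the law of $\mathbf d$ depends on $\mathbf x$ only through $g(\mathbf x)$.*

*Proof.* The pair $(\alpha,\beta)$ is uniform. By (3), $Q_{\alpha\beta}=x_1x_2$, so $A_{\alpha\beta}=g(\mathbf x)$. For any other $(i,j)$, at least one of $s_{ij},s'_{ij}$ has a nonzero coefficient in (4). Given $(a,b)$, the other answers are therefore independent and uniform. ∎

Substituting $c=ab$ makes (4) cubic. Drawing $c$ uniformly keeps it quadratic, but then $A_{\alpha\beta}=g(\mathbf x)-ex_3$, which leaks $x_3$. We need to suppress $\mathbf d$ when $e\ne0$, without exposing $(a,b)$ when $e=0$.

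### B. A Scheme for Every Finite Field

**Theorem 2.** *Over every finite field, $g$ has a quadratic encoding with $\epsilon,\delta\le2^{-\kappa}$ and size $O(q^4\kappa^2)$.*

The mask is built from the alternating form on $\mathbb F^{2m}$,

$$
\omega(\mathbf u,\mathbf v)=\sum_{t=1}^m\big(u_tv_{m+t}-u_{m+t}v_t\big).
$$

This form is nondegenerate. It satisfies $\omega(\mathbf v,\mathbf v)=0$ and $\omega(\mathbf v,\mathbf u)=-\omega(\mathbf u,\mathbf v)$ in every characteristic. Its useful property is that a $2\times2$ linear channel changes it only by the determinant. A receiver that knows the determinant can thus recover the mask without knowing the channel.

**Lemma 2.** *Fix $a,b,c'\in\mathbb F$ and put $\Delta=ab-c'$. For random $\mathbf u,\mathbf v\in\mathbb F^{2m}$, let*

$$
\mathbf y=a\mathbf u+c'\mathbf v,\qquad \mathbf z=\mathbf u+b\mathbf v .
$$

1. *If $\Delta\ne0$, then $(\mathbf y,\mathbf z)$ is uniform and $\omega(\mathbf u,\mathbf v)=\Delta^{-1}\omega(\mathbf y,\mathbf z)$.*
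2. *If $\Delta=0$, then $\mathbf z$ is uniform and $\mathbf y=a\mathbf z$. Conditioned on any value $\mathbf z\neq\mathbf 0$, the element $\omega(\mathbf u,\mathbf v)$ is uniform.*

*Proof.* By bilinearity,

$$
\omega(\mathbf y,\mathbf z)=ab\,\omega(\mathbf u,\mathbf v)+c'\omega(\mathbf v,\mathbf u)=\Delta\,\omega(\mathbf u,\mathbf v).
$$

If $\Delta\ne0$, the map $(\mathbf u,\mathbf v)\mapsto(\mathbf y,\mathbf z)$ is a bijection. This proves the first part.

If $\Delta=0$, then $c'=ab$, so $\mathbf y=a\mathbf z$. The map $(\mathbf u,\mathbf v)\mapsto(\mathbf z,\mathbf v)$ is a bijection, so $\mathbf z$ and $\mathbf v$ are independent and uniform. Moreover,

$$
\omega(\mathbf u,\mathbf v)=\omega(\mathbf z-b\mathbf v,\mathbf v)=\omega(\mathbf z,\mathbf v).
$$

For $\mathbf z\ne\mathbf 0$, this is a nonzero linear function of $\mathbf v$. ∎

We now define one *round* of the encoding. Draw $a,b,c$ and all $s_{ij},s'_{ij}$ uniformly, and form $e$ and $\mathbf d$ as above. For each $h\in\{1,\dots,k\}$ and $\lambda\in\mathbb F^*$, draw $\mathbf u_{h\lambda},\mathbf v_{h\lambda}\in\mathbb F^{2m}$. The output $\Omega$ of the round consists of

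$$
\begin{aligned}
e&=ab-c,\\
\mathbf y_{h\lambda}&=a\mathbf u_{h\lambda}+(c-\lambda)\mathbf v_{h\lambda},\\
\mathbf z_{h\lambda}&=\mathbf u_{h\lambda}+b\mathbf v_{h\lambda},\\
w_h&=d_h+\sum_{\lambda\in\mathbb F^*}\omega(\mathbf u_{h\lambda},\mathbf v_{h\lambda}).
\end{aligned}\tag{5}
$$

Every coordinate has degree at most two in $\mathbf x$ and the randomness. The channel with index $\lambda$ has determinant $e+\lambda$. Hence all channels are invertible if $e=0$, and the one with $\lambda=-e$ is singular otherwise. Call the round *good* if $e=0$.

**Lemma 3.** *The element $e$ is uniform and independent of $(a,b)$. Furthermore:*

1. *In a good round, $g(\mathbf x)$ is a fixed function of $\Omega$. The law of $\Omega$ given $e=0$ depends on $\mathbf x$ only through $g(\mathbf x)$.*
2. *Given any $(a,b,c)$ with $e\ne0$, the laws of $\Omega$ under any two inputs are within distance $kq^{-2m}$.*

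*Proof.* The first assertion holds because $c$ is uniform.

Suppose $e=0$, and fix $a,b$ and all $s_{ij},s'_{ij}$. This fixes $\mathbf d$. By Lemma 2, the pairs $(\mathbf y_{h\lambda},\mathbf z_{h\lambda})$ are independent and uniform, and

$$
w_h=d_h+\sum_{\lambda\in\mathbb F^*}\lambda^{-1}\omega(\mathbf y_{h\lambda},\mathbf z_{h\lambda}). \tag{6}
$$

Thus $\Omega$ determines $\mathbf d$. Conversely, $\Omega$ can be sampled from $\mathbf d$ alone, by drawing uniform pairs and applying (6). Given $e=0$, the pair $(a,b)$ is uniform and $c=ab$. Part 1 now follows from Lemma 1.

Suppose $e\ne0$. Fix $a,b,c$ and all $s_{ij},s'_{ij}$, and put $\lambda_0=-e$. The joint law of the pairs $(\mathbf y_{h\lambda},\mathbf z_{h\lambda})$ does not involve $\mathbf x$. Condition on all of these pairs. The terms of $w_h$ with $\lambda\ne\lambda_0$ are then fixed. If $\mathbf z_{h\lambda_0}\ne\mathbf 0$ for every $h$, Lemma 2 shows that the $k$ terms with $\lambda=\lambda_0$ are independent and uniform. In that case $(w_1,\dots,w_k)$ is uniform, whatever $\mathbf d$ is. The remaining event has probability at most $kq^{-2m}$. Averaging over the $s_{ij},s'_{ij}$ proves part 2. ∎

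*Proof of Theorem 2.* Take $m=\kappa+2$, and output $N=q\kappa$ independent rounds. The decoder uses any good round, and declares an erasure if there is none. By Lemma 3 it never errs, and

$$
\delta=(1-1/q)^{q\kappa}\le2^{-\kappa}.
$$

If $g(\mathbf x)=g(\mathbf x')$, Lemma 3 bounds the distance between the two encodings by

$$
Nkq^{-2m}=q\kappa(q^2+2)\,q^{-2\kappa-4}\le\kappa q^{-2\kappa}\le2^{-\kappa}.
$$

We may therefore let the simulator, on input $\gamma$, encode the vector $(0,0,0,\gamma)$. Each round has $O(kqm)$ monomials, which gives the stated size. ∎

**Remark 2 (What a bad round reveals).** A round with $e\neq0$ usually reveals $a$, since $\mathbf y=a\mathbf z$ on the singular channel. This is harmless. The element $a$ is used only in that round, and $\alpha=x_1-a$ is under the mask.

### C. Perfect Correctness over $\mathbb F_2$

**Theorem 3.** *Over $\mathbb F_2$, the function $g$ has a quadratic encoding with $\delta=0$, $\epsilon\le2^{-\kappa}$ and size $O(\kappa^2)$.*

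To remove erasures, we let every bad round disclose one additive share of $\mathbf x$. The shares are useless unless all rounds are bad, and in that case they determine $\mathbf x$. The disclosure must be error-free in a bad round and must reveal nothing in a good one. We achieve both by using the weight of the query.

*Proof.* Over $\mathbb F_2$, exactly one of the four products $(i+a)(j+b)$ equals $1$. By (3),

$$
\#\{(i,j):1+Q_{ij}=1\}=\begin{cases}3,&e=0,\\ 1,&e=1.\end{cases} \tag{7}
$$

Identify $\mathbb F_2^4$ linearly with $\mathbb K=\mathbb F_{16}$, so that $\mathbf x\in\mathbb K$. Choose five distinct elements of $\mathbb K$, and denote their Vandermonde vectors $(1,\theta,\theta^2)\in\mathbb K^3$ by $\mathbf V_*$ and $\mathbf V_{ij}$, $(i,j)\in\mathbb F_2^2$. Any three of these vectors are linearly independent.

Take $N=\kappa+1$ rounds with $m=\kappa+2$. Draw $\sigma_1,\dots,\sigma_{N-1}\in\mathbb K$, and set $\sigma_N=\mathbf x+\sum_{t<N}\sigma_t$. In round $t$, output $\Omega_t$ from (5) together with

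$$
\mathbf B_t=\sigma_t\mathbf V_*+\sum_{i,j}(1+Q_{ij})\,\tau_{ij}\mathbf V_{ij}. \tag{8}
$$

Here $Q$ is the query of round $t$, and the $\tau_{ij}\in\mathbb K$ are fresh random elements. Multiplication by a constant of $\mathbb K$ is $\mathbb F_2$-linear and $Q_{ij}$ is affine, so (8) is quadratic over $\mathbb F_2$. The total size is $O(\kappa^2)$.

*Correctness.* If some round is good, decode as before. In a bad round, (7) gives $\mathbf B_t=\sigma_t\mathbf V_*+\tau\mathbf V_{ij}$ for some $\tau$ and $(i,j)$. Two such representations of one vector have the same coefficient of $\mathbf V_*$, because their difference involves at most three of the five vectors. Hence $\mathbf B_t$ determines $\sigma_t$. If all rounds are bad, the decoder finds $\mathbf x=\sum_t\sigma_t$ and computes $g(\mathbf x)$.

*Privacy.* Let $g(\mathbf x)=g(\mathbf x')$. Condition on the set of bad rounds and on their triples $(a,b,c)$. The law of this information does not depend on the input. Except with probability $2^{-N}$, at least one round is good. Assume that this is the case.

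In a good round, the sum in (8) runs over three independent vectors with uniform coefficients. Thus $\mathbf B_t$ is uniform and independent of all randomness other than its own $\tau_{ij}$.

The shares $\sigma_t$ of the bad rounds form a proper subset of the shares, so they are independent and uniform. They do not appear in any $\Omega_t$.

Consequently, under our conditioning, $(\mathbf B_t)_t$ is independent of $(\Omega_t)_t$, and its law does not depend on the input. The $\Omega_t$ are conditionally independent of each other, and Lemma 3 applies to each of them with $k=6$. The two encodings are therefore within distance

$$
2^{-N}+6N\,4^{-m}\le2^{-\kappa}.
$$

The simulator again encodes $(0,0,0,\gamma)$. ∎

### D. Gap from Perfect Privacy

The privacy error cannot be removed. The next lemma is a quantitative form of the obstruction in [1].

**Lemma 4.** *Every quadratic encoding of $g$ over $\mathbb F_2$ with length $M$ and $\delta\le1/2$ has $\epsilon\ge2^{-M/2-3}$.*

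*Proof.* For $\boldsymbol\xi\in\mathbb F_2^M$, put

$$
\phi_{\boldsymbol\xi}(\mathbf x)=\mathbb E_{\mathbf r}(-1)^{\langle\boldsymbol\xi,\hat g(\mathbf x,\mathbf r)\rangle}.
$$

Choose two inputs with different values of $g$. Their output laws have $\ell_1$ distance at least $1$. By Cauchy–Schwarz and Parseval, there is a $\boldsymbol\xi$ for which the two values of $\phi_{\boldsymbol\xi}$ differ by at least $2^{-M/2}$. Fix it.

By the normal form of alternating forms, an invertible linear change of $\mathbf r$ gives

$$
\langle\boldsymbol\xi,\hat g\rangle=\sum_{i=1}^{\nu}r_{2i-1}r_{2i}+\sum_i\ell_i(\mathbf x)r_i+\psi_0(\mathbf x),
$$

where the $\ell_i$ are affine and $\psi_0$ is quadratic. Averaging over $\mathbf r$,

$$
\phi_{\boldsymbol\xi}(\mathbf x)=2^{-\nu}\,\mathbb 1_{\mathcal V}(\mathbf x)\,(-1)^{\psi(\mathbf x)}.
$$

Here $\mathcal V$ is the affine subspace on which $\ell_i=0$ for all $i>2\nu$, and $\psi=\psi_0+\sum_{i\le\nu}\ell_{2i-1}\ell_{2i}$ is quadratic. Our choice of $\boldsymbol\xi$ forces $2^{-\nu}\ge2^{-M/2-1}$.

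On a fiber of $g$, privacy allows $\phi_{\boldsymbol\xi}$ to vary by at most $4\epsilon$. If $4\epsilon<2^{-\nu}$, it is constant on each of the two fibers, with different values. If one of the values is zero, the other fiber equals $\mathcal V$. Otherwise, $g$ equals $\psi$ or $\psi+1$. But neither fiber of $g$ is affine, and $g$ is not quadratic. Hence $4\epsilon\ge2^{-\nu}$. ∎

Thus the optimal length for privacy error $2^{-\kappa}$ lies between $2\kappa-6$ and $O(\kappa^2)$.

## IV. Encoding Arbitrary Functions

The following theorem is our main result.

**Theorem 4.** *Let the coordinates of $f:\mathbb F^n\to\mathbb F^l$ be computed by branching programs with $S$ vertices in total. For every $\kappa$, the function $f$ has an encoding of degree two with $\epsilon,\delta\le2^{-\kappa}$ and size $\mathrm{poly}(S,q)\cdot\kappa^2$.*

*Over $\mathbb F_2$, the encoding can be taken to have $\delta=0$ and locality three. The encoding, its decoder and its simulator are computable in time $\mathrm{poly}(S,q,\kappa)$.*

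Since every function has a branching program, every function has a statistically private quadratic encoding.

*Proof.* By Theorem 1 and composition, it suffices to encode a map $p$ of degree at most three. Let $G$ be its size.

Split every coordinate of $p$ as in (1). This gives $G$ values $\gamma_1,\dots,\gamma_G$. They are uniform subject to their sums within each coordinate being $p(\mathbf x)$. Each $\gamma_t$ is the value of $g$ at four affine forms: the three factors of a monomial, padded with constants if needed, and $\rho_t-\rho_{t-1}$.

Encode each of these $G$ gates with independent randomness and parameter $\kappa'=\kappa+\lceil\log G\rceil$. Use Theorem 2, or Theorem 3 over $\mathbb F_2$. Substituting affine forms in a quadratic polynomial leaves it quadratic. The size is $O(q^4G\kappa'^2)$.

The decoder recovers the $\gamma_t$ and adds them within each coordinate. It declares an erasure with probability at most $G2^{-\kappa'}\le2^{-\kappa}$, and never does so over $\mathbb F_2$.

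The simulator samples the $\gamma_t$ from their law given $p(\mathbf x)$, and runs the gate simulator on each. For fixed $\mathbf x$ and fixed splitting randomness, the gate encodings are independent, and each is within $2^{-\kappa'}$ of its simulation. Averaging over the splitting randomness gives $\epsilon\le G2^{-\kappa'}\le2^{-\kappa}$.

Finally, over $\mathbb F_2$, apply (2) to every output bit. This replaces the bit by a uniform string with that parity. It therefore changes neither error, preserves degree two, and gives locality three. ∎

**Remark 3 (Multiparty encodings).** Let several parties hold parts of $\mathbf x$, and let $\mathbf r$ be the sum of random vectors chosen by the parties. The encoding is still quadratic, and $\mathbf r$ is uniform given the data of any proper subset of the parties. Theorem 4 thus gives a statistically private encoding in the model of [6], [8] against every coalition, with no preprocessing.

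### A. One-Way Functions of Locality Three

Locality two is impossible for a one-way function, since inversion is then an instance of 2-SAT. The following corollary therefore gives the optimal locality under the general assumption for which [4] obtained locality four.

**Corollary 1.** *If there is a one-way function computed by polynomial-time constructible formulas or branching programs over $\mathbb F_2$, then there is a one-way function of degree two and locality three.*

*Proof.* We follow the argument of [4]. For inputs of length $n$, apply Theorem 4 to the one-way function $f$ with $\kappa=n$. Regard $\hat f$ as a deterministic function of $(\mathbf x,\mathbf r)$. Its input length is polynomial in $n$, and other lengths are handled by padding.

Suppose an efficient algorithm inverts $\hat f$ with probability $\eta$. By perfect correctness, any preimage $(\mathbf x',\mathbf r')$ of $\hat f(\mathbf x,\mathbf r)$ satisfies $f(\mathbf x')=f(\mathbf x)$. Given $f(\mathbf x)$, run the algorithm on $\mathsf{Sim}(f(\mathbf x))$ and output $\mathbf x'$. By privacy, this inverts $f$ with probability at least $\eta-2^{-n}$. Hence $\eta$ is negligible. ∎

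### B. The Entropy of Quadratic Maps

For a polynomial map $p$ over $\mathbb F_2$, let $H(p)$ be the Shannon entropy of its output on a uniform input. Approximating $H(p)$ within an additive constant is complete for $\mathrm{SZK}_L$ when $p$ has degree three [7].

**Corollary 2.** *Given a map $p$ of degree three over $\mathbb F_2$, one can construct in polynomial time two maps $p_1,p_0$ of degree two and locality three such that*

$$
|H(p_1)-H(p_0)-H(p)|\le0.01 .
$$

*Hence approximating the entropy within an additive constant is equally hard in degrees two and three, under polynomial-time Turing reductions.*

*Proof.* Let $\hat p$ be the encoding constructed in the proof of Theorem 4, and let $M$ be its length. Put $p_1(\mathbf x,\mathbf r)=\hat p(\mathbf x,\mathbf r)$ and $p_0(\mathbf r)=\hat p(\mathbf 0,\mathbf r)$.

We first show that $H(\mathsf{Sim}(\mathbf y))$ has the same value $H_0$ for all $\mathbf y$. The simulator has three stages, and the input of each stage is determined by its output. The splitting and localizing stages add fixed amounts of entropy. In (5) and (8), the variable $x_4$ occurs only in monomials of degree one. The encodings of $(0,0,0,0)$ and $(0,0,0,1)$ are thus translates of each other, so the gate stage also adds a fixed amount.

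Since $\mathbf y$ is determined by $\mathsf{Sim}(\mathbf y)$, for uniform $\mathbf x$ we get

$$
H\big(\mathsf{Sim}(p(\mathbf x))\big)=H(p)+H_0,\qquad H\big(\mathsf{Sim}(p(\mathbf 0))\big)=H_0 .
$$

These two laws are within $2^{-\kappa}$ of the output laws of $p_1$ and $p_0$, respectively. By Fano's inequality for an optimal coupling, each entropy changes by at most $2^{-\kappa}M+h_b(2^{-\kappa})$, where $h_b$ is the binary entropy function. As $M=O(G(\kappa+\log G)^2)$, a choice $\kappa=O(1+\log G)$ makes the total error at most $0.01$.

Applying the construction to several independent copies of $p$, and dividing by their number, reduces any constant approximation error to any other. ∎

## V. Conclusion

We showed that every function has a randomized encoding of degree two with statistical privacy. Over $\mathbb F_2$, the encoding is perfectly correct and has locality three. The main step was a mask that a linear channel preserves up to its determinant, which lets a quadratic map release an answer only when a hidden quadratic relation holds.

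Some quantitative questions remain. The optimal length for a single gate is determined only between orders $\kappa$ and $\kappa^2$. Over larger fields, our encoding has a small erasure probability, and its size is polynomial in $q$ rather than in $\log q$.

## References

[1] Y. Ishai and E. Kushilevitz, "Randomizing polynomials: A new representation with applications to round-efficient secure computation," in *FOCS*, 2000.

[2] Y. Ishai and E. Kushilevitz, "Perfect constant-round secure computation via perfect randomizing polynomials," in *ICALP*, 2002.

[3] R. Cramer, S. Fehr, Y. Ishai, and E. Kushilevitz, "Efficient multi-party computation over rings," in *EUROCRYPT*, 2003.

[4] B. Applebaum, Y. Ishai, and E. Kushilevitz, "Cryptography in NC⁰," *SIAM Journal on Computing*, vol. 36, no. 4, 2006.

[5] B. Applebaum, "Garbled circuits as randomized encodings of functions: A primer," in *Tutorials on the Foundations of Cryptography*, Springer, 2017.

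[6] B. Applebaum, Z. Brakerski, and R. Tsabary, "Perfect secure computation in two rounds," in *TCC*, 2018.

[7] Z. Dvir, D. Gutfreund, G. N. Rothblum, and S. Vadhan, "On approximating the entropy of polynomial mappings," in *Innovations in Computer Science*, 2011.

[8] B. Applebaum, Y. Ishai, O. Karni, and A. Patra, "Quadratic multiparty randomized encodings beyond honest majority and their applications," in *CRYPTO*, 2022.

[9] H. Lin, T. Liu, and H. Wee, "Information-theoretic 2-round MPC without round collapsing: Adaptive security, and more," in *TCC*, 2020.

[10] S. Halevi, Y. Ishai, E. Kushilevitz, and T. Rabin, "Additive randomized encodings and their applications," in *CRYPTO*, 2023.

[11] N. Bitansky, S. Erabelli, R. Garg, and Y. Ishai, "Shuffling is universal: Statistical additive randomized encodings for all functions," Cryptology ePrint Archive, Paper 2025/1442.

[12] O. Shmuel and A. Cohen, "Private information retrieval over Gaussian MAC," arXiv:2001.03753, 2020.

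[13] B. Chor, O. Goldreich, E. Kushilevitz, and M. Sudan, "Private information retrieval," in *FOCS*, 1995.

[14] D. Beaver, "Efficient multiparty protocols using circuit randomization," in *CRYPTO*, 1991.

[15] Y. Gertner, Y. Ishai, E. Kushilevitz, and T. Malkin, "Protecting data privacy in private information retrieval schemes," in *STOC*, 1998.
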